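\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fx}{\mathfrak x}
\newcommand{\sR}{\mathsf R}
\newcommand{\sL}{\mathsf L}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[A fourth moment theorem for products of random matrices]{A fourth moment theorem for products of random matrices in the critical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

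\begin{abstract}
The largest singular values of a product of $M$ complex Ginibre matrices of size $N$ converge, as $M/N\to\alpha$, to the critical determinantal process. We give a criterion for this limit and for its real counterpart. It applies to products of i.i.d.\ random matrices with no invariance, no independence between entries and no density. If a factor has the same law as its adjoint, the criterion involves three scalar moments of short products: the expected sum of the fourth powers of the singular values, and the second and fourth central moments of the squared Hilbert--Schmidt norm. Under uniform integrability the criterion is also necessary, and a Clifford group example shows that moments of third order do not suffice. As an application, we find the limit law of the largest singular values of the simple random walks on $\mathrm{SL}_N(\Z)$ and $\mathrm{SL}_N(\Z[i])$ after order $N^2$ steps.
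\end{abstract}

\maketitle

\section{Introduction}
Long products of large random matrices describe chaotic dynamics, random walks on linear groups, deep neural networks and monitored quantum systems. When the number of factors is comparable to the size, the largest singular values obey neither the Gaussian law of the classical theory of products nor the Tracy--Widom law of a single large matrix.

For complex Ginibre factors the limit in this regime was found by Akemann, Burda, and Kieburg~\cite{ABK} and by Liu, Wang, and Wang~\cite{LWW}. It is called the \textit{critical determinantal process}. Berezin and Strahov~\cite{BS} expressed the law of its rightmost particle through a Riemann--Hilbert problem, and Berezin~\cite{Berezin} proved its number rigidity. The interest in this process rests on the belief that it is universal. Ahn~\cite{Ahn} confirmed this for right unitarily invariant factors. On the basis of replica calculations, De Luca, Liu, Nahum, and Zhou~\cite{DLNZ} predicted a far larger universality class, defined by no particular structure of the factors.

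In this paper we ask which products belong to this class, and we answer in terms of moments. We start from an i.i.d.\ sequence of real or complex matrices and assume nothing about their structure. We show that the joint limit law of all the largest singular values, at all times of the critical scale, is forced by a few scalar moments of order at most four at small times (Theorems~\ref{main} and~\ref{general}). One of the conditions is the case of equality in Bessel's inequality. Another says that a fourth cumulant is negligible.

The criterion can be checked for models that are far from Gaussian. We do this for a class of walks that change boundedly many coordinates at each step. It contains the simple random walk on $\mathrm{SL}_N(\Z[i])$ generated by elementary matrices. The norm of this walk follows the distribution of Berezin and Strahov, convolved with an explicit Gaussian (Corollary~\ref{SL}).

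The proof follows the Gram matrix of finitely many Gaussian vectors under the product. This matrix is a martingale, so its limit is determined by its quadratic variation once jumps are excluded. The main observation is that both the quadratic variation and the jumps are controlled by Hilbert--Schmidt norms of tensors, and that these norms are themselves scalar moments of products.

The paper is organized as follows. In \textbf{Section~\ref{S2}} we recall the critical process and describe the products under study. \textbf{Section~\ref{S3}} states the results, and \textbf{Section~\ref{S4}} relates them to earlier work. The proofs occupy \textbf{Sections~\ref{S5}--\ref{S9}}. In \textbf{Section~\ref{S5}} we collect properties of a diffusion on positive definite matrices, and in \textbf{Section~\ref{S6}} we show that the Gram matrices converge to it. \textbf{Section~\ref{S7}} verifies the criterion for invariant and for sparse factors. In \textbf{Section~\ref{S8}} we recover the singular values from the Gram matrices. \textbf{Section~\ref{S9}} completes the proofs.

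\section{Products of random matrices and the critical process}
\label{S2}
The critical process with parameter $\alpha>0$ is the determinantal point process on $\R$ with the kernel
\begin{equation}
K_\alpha(x,y)=\frac1{(2\pi i)^2}\int\limits_{1-i\infty}^{1+i\infty}ds\int\limits_\gamma dz\,\frac{\Gamma(z)}{\Gamma(s)}\,\frac{e^{\alpha(s^2-z^2)/2+xz-ys}}{s-z}.
\end{equation}
Here $\gamma$ comes from $-\infty$, goes around $0,-1,-2,\ldots$ counterclockwise, and stays to the left of the $s$-contour. We write $\mathcal P_\alpha(a)$ for the probability of having no particles in $(a,+\infty)$. This is the function studied in~\cite{BS}. We will use the following result.

\begin{thm}[Liu, Wang, and Wang~\cite{LWW}]
\label{LWWthm}
Let $\Pi$ be a product of $M$ independent $N\times N$ matrices with i.i.d.\ standard complex Gaussian entries, and let $M/N\to\alpha>0$. The eigenvalues of $\log(\Pi^*\Pi)$, shifted by $-(M+1)(\log N-1/(2N))$, form a determinantal process whose kernel converges to $K_\alpha$ uniformly on compact sets.
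\end{thm}

We turn to general factors. Let $\F=\R$ and $\beta=1$, or $\F=\C$ and $\beta=2$. In the real case, Hermitian and unitary mean symmetric and orthogonal. The symbol $\|\cdot\|$ stands for the Hilbert--Schmidt norm. For every $N$, let $X$ be a random $N\times N$ matrix over $\F$ with $\E\|X\|^8<\infty$, and let $X_1,X_2,\ldots$ be independent copies of it. Set
\[
\Pi_{m,n}=X_nX_{n-1}\cdots X_{m+1},\qquad \Pi_n=\Pi_{0,n}.
\]
Throughout, we normalize $X$ so that a deterministic matrix $H\ge0$ satisfies
\begin{equation}
\label{balanced}
\E\,X^*HX=\E\,XHX^*=H,\qquad \Tr H^2=1.
\end{equation}
If $\E X^*X=\E XX^*=I$, we take $H=N^{-1/2}I$.

Condition~\eqref{balanced} is essentially a choice of scale and of coordinates. The map $C\mapsto\E X^*CX$ has a nonnegative eigenvector for its spectral radius~\cite{EHK}. If $X\not\equiv0$ has the same law as $X^*$, this map is self-adjoint, and~\eqref{balanced} holds after multiplying $X$ by a constant. In general, suppose that the map and its adjoint have positive definite eigenvectors $H_+$ and $H_-$, as they do when the map is irreducible~\cite{EHK}. Then~\eqref{balanced} holds for a multiple of $VXV^{-1}$, where $V>0$ solves $V^2H_-V^2=H_+$.

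Let $x(n)=(x_1(n)\ge x_2(n)\ge\ldots)$ be the squared singular values of
\[
W_n=H^{1/2}\Pi_nH^{1/2},
\]
completed by zeros. For $H=N^{-1/2}I$ these are the squared singular values of $\Pi_n$ divided by $N$. We set
\begin{equation}
Z_n=\sum_ix_i(n),\qquad p_n=\sum_ix_i(n)^2,\qquad A_n=\Pi_nH\Pi_n^*,\qquad B_n=\Pi_n^*H\Pi_n.
\end{equation}
Thus $Z_n=\Tr HB_n$, $p_n=\Tr HB_nHB_n$ and $\E Z_n=1$. A prime on a random matrix denotes an independent copy, and
\begin{equation}
w_n=\Tr\,(B_n-H)(B_n'-H).
\end{equation}

Finally, we describe the diffusion that governs the limit. Fix $k\ge1$ and $\tau\ge0$. For Hermitian $k\times k$ matrices put
\begin{equation}
\label{Theta}
\Theta_Q(C,\tilde C)=\tau\,\Tr(CQ)\Tr(\tilde CQ)+\frac2\beta\Tr(CQ\tilde CQ).
\end{equation}
Let $S_t=S_t^{(k)}$ be the continuous martingale with values in positive definite $k\times k$ matrices such that
\begin{equation}
\label{bracket}
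S_0=I,\qquad d\langle\Tr CS,\Tr\tilde CS\rangle_t=\Theta_{S_t}(C,\tilde C)\,dt.
\end{equation}
It exists and is unique in law (see Section~\ref{S5}).

\section{Main result}
\label{S3}
The first statement defines the limit for both values of $\beta$.

\begin{prop}
\label{limit}
Let $\tau=0$. As $k\to\infty$, the decreasing sequence of eigenvalues of $S_t^{(k)}/k$ converges in law in $\ell^2$, jointly for finitely many $t>0$, to a summable sequence $\fx^\beta(t)$ with positive terms. For $\beta=2$, the points $\log\fx^2_i(\alpha)+\alpha/2$ form the critical process with parameter $\alpha$.
\end{prop}

Let $\omega$ be a standard Brownian motion independent of $\fx^\beta$, and set
\[
\fx^{\beta,\tau}(t)=e^{\sqrt\tau\,\omega_t-\tau t/2}\,\fx^\beta(t).
\]
Let $T=T(N)\to\infty$. We say that $X$ \textit{has the critical limit with parameters $(T,\tau)$} if, whenever $n_j/T\to t_j>0$ for $j=1,\ldots,r$,
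\[
\big(x(n_1),\ldots,x(n_r)\big)\longrightarrow\big(\fx^{\beta,\tau}(t_1),\ldots,\fx^{\beta,\tau}(t_r)\big)\quad\text{in law in }(\ell^1)^r.
\]
For $\beta=2$ and $\tau=0$ this gives, in particular,
\[
\mathbb P\{\log x_1(n)+\alpha/2\le a\}\to\mathcal P_\alpha(a),\qquad n/T\to\alpha.
\]

Our conditions concern the limit $N\to\infty$ followed by $t\to0$. We write $a_n\doteq\varphi(t)+o(t^j)$ if the supremum of $\limsup_N|a_n-\varphi(t)|$ over all sequences $n=n(N)$ with $n/T\to t$ is $o(t^j)$ as $t\downarrow0$.

\begin{thm}
\label{main}
Let $X$ have the same law as $X^*$, and let $T\to\infty$ and $\tau\ge0$. Suppose that
\begin{align}
\E\,p_n&\doteq t+o(t),\label{Ca}\\
\E(Z_n-1)^2&\doteq\tau t+\Big(\tau^2+\frac2\beta\Big)\frac{t^2}2+o(t^2),\label{Cb}\\
\E(Z_n-1)^4&\doteq3\tau^2t^2+o(t^2).\label{Cc}
\end{align}
Then $X$ has the critical limit with parameters $(T,\tau)$.

Conversely, suppose that $X$ has this limit and that $Z_n^4$ is uniformly integrable whenever $n/T\to t$ with $t$ small. Then~\eqref{Ca}--\eqref{Cc} hold.
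\end{thm}

Without the symmetry between $X$ and $X^*$, the criterion involves two independent copies of a short product.

\begin{thm}
\label{general}
Suppose that $\Tr H^4\to0$, and that there are integers $d=d(N)\ge1$ with $\delta=d/T\to0$ such that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\E\,p_d-\Tr H^4=\delta+o(\delta)$ and $\Var Z_d=\tau\delta+o(\delta)$;
\item $\E\,w_d^2=(\tau^2+2/\beta)\delta^2+o(\delta^2)$ and $\E\,w_d^4=o(\delta^2)$;
\item $\limsup_N\E(\Tr A_nA_n')^4<\infty$ for $n=\lfloor t_0T\rfloor$ and some $t_0>0$.
\end{enumerate}
Then $X$ has the critical limit with parameters $(T,\tau)$.

Suppose in addition that $X^*$ satisfies the same assumptions. Let $L$ and $R$ be deterministic, with $0\le L,R\le cH$ for a constant $c$ and $\Tr LH=\Tr RH=1$. Then, for $n/T\to t>0$, the squared singular values of $L^{1/2}\Pi_nR^{1/2}$ differ from $x(n)$ by a sequence that tends to zero in $\ell^2$ in probability.
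\end{thm}

If $H$ has bounded condition number, one can take $L=R=I/\Tr H$. The last statement then concerns the ordinary singular values of $\Pi_n$.

\begin{rem}
\label{diagonal}
All the assumptions of Theorem~\ref{general} except (iii) follow from
\begin{equation}
\label{smallt}
\begin{gathered}
\E\,p_n\doteq t+o(t),\qquad\Var Z_n\doteq\tau t+o(t),\\
\E\,w_n^2\doteq(\tau^2+2/\beta)t^2+o(t^2),\qquad\E\,w_n^4\doteq o(t^2).
\end{gathered}
\end{equation}
Indeed, $\Tr H^4\le\E p_n$ by Jensen's inequality, so $\Tr H^4\to0$. It remains to take $d=\lfloor t_NT\rfloor$ with $t_N\to0$ slowly enough.
\end{rem}

The next proposition shows that order four is the exact threshold. Let $N=2^m$, let $\sigma$ be the Pauli matrix $\diag(1,-1)\otimes I$, and consider
\begin{equation}
\label{clifford}
X=2^{-1/2}\,V(I+\sigma)V',
\end{equation}
where $V$ and $V'$ are independent random unitary matrices.

\begin{prop}
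\label{sharp}
\leavevmode
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Suppose that the entries of $\sqrt NX$ and their conjugates have the same joint moments of order at most eight as those of a Ginibre matrix over $\F$. Then $X$ has the critical limit with parameters $(N,0)$. The same limit holds for~\eqref{clifford} with Haar distributed $V,V'$.
\item Let $V,V'$ in~\eqref{clifford} be uniform on the Clifford group. Then $X$ has the same law as $X^*$ and satisfies~\eqref{Ca} and~\eqref{Cb} with $T=N$, $\tau=0$. The expectations of $Z_n^3$, $Z_np_n$ and $\sum_ix_i(n)^3$ are the same as in the Haar case. Nevertheless, $X$ does not have the critical limit.
\end{enumerate}
\end{prop}

We now apply the criterion to sparse factors. Let $\mu=\{\pm1\}$ if $\F=\R$, and $\mu=\{\pm1,\pm i\}$ if $\F=\C$. Fix a random $r\times r$ matrix $g$ over $\F$ with $\E\|g\|^8<\infty$ which is not almost surely unitary. Independently, choose a uniform $r$-tuple of distinct coordinates of $\F^N$ and a diagonal $r\times r$ matrix $D$ with independent uniform entries in $\mu$. Let $Y$ act by $DgD^{-1}$ on the chosen coordinates and by the identity on the others. Put
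\[
\kappa_p=\E\sum_{s,u=1}^r|g_{su}|^{2p}-r,\qquad h=g^*g-I,\qquad\tilde h=gg^*-I.
\]

\begin{thm}
\label{sparse}
Suppose that $\kappa_4<4\kappa_1$. Then $\kappa_2<2\kappa_1$, and $X=(1+\kappa_1/N)^{-1/2}\,Y$ has the critical limit with parameters $(N^2/\nu,\tau)$, where
\[
\nu=\E\Tr h^2+\chi,\qquad\tau=\frac{\Var(\Tr h)+\chi}\nu,\qquad\chi=\frac{\big(\E\sum_sh_{ss}^2\big)\big(\E\sum_s\tilde h_{ss}^2\big)}{2\kappa_1-\kappa_2}.
\]
\end{thm}

\begin{cor}
\label{SL}
Consider the simple random walk on $\mathrm{SL}_N(\Z)$ or $\mathrm{SL}_N(\Z[i])$ with steps $I+\varepsilon E_{jk}$, where the pair $j\ne k$ and $\varepsilon\in\mu$ are uniform. Let $s_1\ge s_2\ge\ldots$ be its singular values after $n$ steps, and let $4n/N^2\to\alpha>0$. Then, jointly for finitely many $j$,
\[
\log s_j^2-\frac nN-\log N+\frac{3\alpha}4\longrightarrow\log\fx_j^\beta(\alpha)+\frac\alpha2+\frac{\sqrt\alpha}2\,\mathcal G
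\]
in law, where $\mathcal G$ is an independent standard Gaussian variable. In particular, for $\mathrm{SL}_N(\Z[i])$,
\[
\mathbb P\Big\{\log s_1^2\le\frac nN+\log N-\frac{3\alpha}4+a\Big\}\longrightarrow\E\,\mathcal P_\alpha\Big(a-\frac{\sqrt\alpha}2\,\mathcal G\Big).
\]
\end{cor}

\section{Comments on Theorems~\ref{main} and~\ref{general} and related works}
\label{S4}
\subsection{}
The closest earlier result is that of Ahn~\cite{Ahn}. It treats complex, right unitarily invariant factors whose singular values stay in a compact subset of $(0,\infty)$, by means of spherical transforms. Ahn allows factors that are not identically distributed, which we do not. For $\beta=2$, the limit in Proposition~\ref{limit} is also due to him. For real Ginibre factors, Liu and Zou~\cite{LiuZou} proved the Airy limit when $M=o(N)$; they point out that little is known about the edge when $M\asymp N$. Without invariance, see Hanin and Nica~\cite{HN} for the image of a single vector, and Hanin and Jiang~\cite{HJ} for the global distribution of singular values. Both works assume independent entries.

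\subsection{}
\label{comment:bessel}
The first condition in (ii) says that an inequality is saturated. The proof of Lemma~\ref{bessel} shows that every ensemble with $\Tr H^4\to0$ satisfies
\[
\E\,w_d^2\ge(1-o(1))\Big((\Var Z_d)^2+\frac2\beta\,(\E\,p_d-\Tr H^4)^2\Big).
\]
Thus the critical process arises when $w_d$ fluctuates as little as the two quantities in (i) permit, and has no large jumps.

One may take $d=1$. Also, (iii) holds if the operator norm of $\E(X\otimes\bar X)^{\otimes4}$ is at most $1+O(1/T)$. In this form, all the assumptions concern a single factor.

\subsection{}
Theorem~\ref{main} resembles the fourth moment theorem of Nualart and Peccati~\cite{NP}, the characterization of quasi-random graphs by Chung, Graham, and Wilson~\cite{CGW}, and Larsen's alternative~\cite{Katz}. In each of them, extremality of a low moment determines the whole limiting object. It differs from the four moment theorem of Tao and Vu~\cite{TV}, which compares matrices with independent entries one entry at a time.

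\subsection{}
The argument of De Luca, Liu, Nahum, and Zhou~\cite{DLNZ} is based on the operators $\E(X\otimes\bar X)^{\otimes q}$ for all numbers $q$ of replicas; see Gerbino et al.~\cite{Gerbino} for the real case. Theorem~\ref{general} gives a rigorous form of this universality in which only $q\le4$ is needed. That Clifford dynamics has a different scaling limit is known in physics; see Magni et al.~\cite{Magni}.

\subsection{}
Two ingredients of the proof are borrowed. The diffusion~\eqref{bracket} is closely related to the Brownian motion of ellipsoids of Norris, Rogers, and Williams~\cite{NRW}. Li, Nica, and Roy~\cite{LNR} obtained it as the limit of Gram matrices for Gaussian factors; see also~\cite{LDNR}. The recovery of the largest eigenvalues of a matrix from its finite random compressions goes back to Olshanski and Vershik~\cite{OV}, and was used in a dynamical setting by Assiotis and Mirsajjadi~\cite{AM}. The new steps are the control of the Gram matrix by scalar moments (Lemmas~\ref{bessel} and~\ref{increments}), the passage from small times to all times (Lemma~\ref{restart}), and the reduction to a fourth cumulant in Section~\ref{S9}.

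\subsection{}
Theorem~\ref{sparse} covers some nonlinear chaotic systems. Consider the random volume preserving map of the torus $(\R/2\pi\Z)^N$ that replaces $\theta_j$ by $\theta_j+K\sin(\theta_k+\phi)$, with uniform $j\ne k$ and a uniform phase $\phi$. Along any orbit of a composition of independent such maps, the Jacobians are independent copies of $I+K\cos\phi\,E_{jk}$. The condition $\kappa_4<4\kappa_1$ reads $0<K^6<256/35$. In this range, the largest finite-time Lyapunov exponents at times of order $N^2$ are described by $\fx^{1,\tau}$.

We do not claim that the condition $\kappa_4<4\kappa_1$ is optimal. Some restriction is natural, because strongly disordered sparse products are expected to freeze; see Cook and Derrida~\cite{CD}.

\subsection{}
Our results concern the upper edge at times comparable to $T$. They make no claim about the bulk, about the regime $n=o(T)$, or about the limit $n\to\infty$ at fixed $N$.

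\section{Properties of the limiting diffusion}
\label{S5}
Let $\Xi_t$ be the Brownian motion in Hermitian $k\times k$ matrices with
\[
\E\Tr(C\Xi_t)\Tr(\tilde C\Xi_t)=t\,\Theta_I(C,\tilde C).
\]
Then $\E\,\Xi_1^2=c_kI$ with $c_k=\tau+2/\beta+k-1$. The solution of the linear equation
\[
d\Upsilon=\tfrac12\,d\Xi\,\Upsilon-\tfrac18c_k\Upsilon\,dt,\qquad\Upsilon_0=I,
\]
is invertible and has all moments. The process $S=\Upsilon^*\Upsilon$ satisfies $dS=\Upsilon^*d\Xi\,\Upsilon$, and hence~\eqref{bracket}. The form $\Theta_Q$ is smooth and nondegenerate on the open cone $Q>0$, so~\eqref{bracket} determines the law of $S$. We also get, in every $L^p$,
\begin{equation}
\label{shortS}
S_t=I+\Xi_t+O(t),\qquad t\to0.
\end{equation}
The transition semigroup is $P_tf(Q)=\E f(Q^{1/2}S_tQ^{1/2})$. It extends by continuity to the closed cone $Q\ge0$. For $C\ge0$ we set $f_C(Q)=\exp(-\Tr CQ)$.

\begin{lem}
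\label{Sprop}
\leavevmode
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The process $S$ with parameter $\tau$ has the law of $e^{\sqrt\tau\omega_t-\tau t/2}$ times the process with parameter $0$.
\item The function $P_tf_C$ has derivatives of every order that are bounded on the closed cone, uniformly for bounded $t$.
\item For a $K\times k$ matrix $D$ and a $K\times K$ matrix $Q\ge0$, one has $P_tf_{DCD^*}(Q)=P_tf_C(D^*QD)$.
\item Let $S^{(K)}$ be the upper left corner of $S^{(K+1)}$. Then
\[
\E\big[\det S_t^{(K+1)}/\det S_t^{(K)}\big]=e^{-Kt}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows by comparing brackets. The form of~\eqref{bracket} is also preserved by unitary conjugation and by passing to a corner. Hence $S$ is unitarily invariant, and a corner of $S^{(K+1)}$ is a copy of $S^{(K)}$. Therefore
\[
P_tf_C(Q)=\E\exp(-\Tr Q^{1/2}CQ^{1/2}S_t)
\]
depends only on the nonzero eigenvalues of $CQ$, and not on the dimension. This gives (c). It also gives
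\[
P_tf_C(Q)=\E\exp(-\Tr C^{1/2}S_tC^{1/2}Q),
\]
from which (b) follows.

By It\^o's formula, $\log\det S^{(k)}$ has drift $-kc_k/2$. Thus the logarithm of the ratio in (d) has drift $-K-(\tau+2/\beta)/2$. Its martingale part is $\int\Tr(C\,dS)$ with $S=S^{(K+1)}$ and $C=S^{-1}-\big((S^{(K)})^{-1}\oplus0\big)$. Since $CS$ is an idempotent of rank one, the bracket of this martingale is $(\tau+2/\beta)t$. This proves (d).
\end{proof}

\section{Reduction to a diffusion of Gram matrices}
\label{S6}
In this section the assumptions of the first part of Theorem~\ref{general} are in force. Fix $k$ and $c$, and let $R_1,\ldots,R_k$ be deterministic matrices with $0\le R_j\le cH$ and $\Tr R_jH=1$. Let $U_0$ be an $N\times k$ matrix independent of $X_1,X_2,\ldots$, whose columns are independent centered Gaussian vectors with covariances $R_j$ (circular, if $\F=\C$). Set
\[
U_n=\Pi_nU_0,\qquad Q_n=U_n^*HU_n,\qquad\cF_n=\sigma(U_0,X_1,\ldots,X_n).
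\]
By~\eqref{balanced}, $Q_n$ is a martingale with mean $I$. The entries of $Q_0$ have variances at most $2c^2\Tr H^4$, so $Q_0\to I$ in probability.

\begin{prop}
\label{gram}
If $n_j/T\to t_j\ge0$, then $(Q_{n_1},\ldots,Q_{n_r})\to(S_{t_1},\ldots,S_{t_r})$ in law.
\end{prop}

Let $\mathcal H$ be the real Hilbert space of Hermitian $N\times N$ matrices with $\langle C,\tilde C\rangle=\Tr C\tilde C$. For a random element $C$ of $\mathcal H$ we have the identity
\begin{equation}
\label{replica}
\big\|\E\,C^{\otimes q}\big\|^2=\E\langle C,C'\rangle^q.
\end{equation}
Define $\Omega\in\mathcal H^{\otimes2}$ by $\langle C\otimes\tilde C,\Omega\rangle=\Tr CH\tilde CH$.

\begin{lem}
\label{bessel}
The tensor $\mathcal E=\E(B_d-H)^{\otimes2}-\delta\big(\tau H\otimes H+\frac2\beta\Omega\big)$ satisfies $\|\mathcal E\|=o(\delta)$.
\end{lem}
\begin{proof}
Computing in an eigenbasis of $H$, we find
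\[
\|H\otimes H\|^2=1,\qquad\langle H\otimes H,\Omega\rangle=\Tr H^4,\qquad\|\Omega\|^2=\frac\beta2+\Big(1-\frac\beta2\Big)\Tr H^4.
\]
The tensor $\Sigma=\E(B_d-H)^{\otimes2}$ satisfies
\[
\|\Sigma\|^2=\E\,w_d^2,\qquad\langle\Sigma,H\otimes H\rangle=\Var Z_d,\qquad\langle\Sigma,\Omega\rangle=\E\,p_d-\Tr H^4.
\]
Expanding the square and using (i) and (ii), we obtain
\[
\|\mathcal E\|^2=(1-2+1)(\tau^2+2/\beta)\delta^2+o(\delta^2).\qedhere
\]
\end{proof}

\begin{lem}
\label{increments}
Let $\Delta=Q_{m+d}-Q_m$. Uniformly in $m\le t_0T$, we have $\E\|Q_m\|^4=O(1)$ and $\E\|\Delta\|^4=o(\delta)$. For fixed Hermitian $C$ and $\tilde C$, we also have
\begin{equation}
\label{qv}
\E\big[\Tr(C\Delta)\Tr(\tilde C\Delta)\,\big|\,\cF_m\big]=\delta\,\Theta_{Q_m}(C,\tilde C)+o(\delta)\quad\text{in }L^2.
\end{equation}
\end{lem}
\begin{proof}
The matrix $A_m$ has the law of $X_1\cdots X_mHX_m^*\cdots X_1^*$, which is a martingale in $m$. The inner product of two independent copies of this martingale is again a martingale. Hence $\E\langle A_m,A_m'\rangle^4$ is nondecreasing in $m$, and by (iii) it is bounded for $m\le t_0T$.

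Let $z\in\F^k$ be a unit vector and $u=U_mz$. Given $\Pi_m$, the vector $u$ is Gaussian with covariance at most $cA_m$. A nonnegative quadratic form $\varphi$ in Gaussian variables satisfies $\E\varphi^4\le105(\E\varphi)^4$. Applying this first to $u$ and then to an independent copy $u'$, we get
\[
\E|u^*u'|^8\le105^2c^8\,\E\langle A_m,A_m'\rangle^4=O(1).
\]
Take four such vectors $u_j=U_mz_j$. By H\"older's inequality,
\begin{equation}
\label{key}
\Big\|\E\bigotimes_{j=1}^4u_ju_j^*\Big\|^2=\E\prod_{j=1}^4|u_j^*u_j'|^2=O(1).
\end{equation}

We now pair the tensor in~\eqref{key} with three different tensors. Pairing with $H^{\otimes4}$ gives $\E(z^*Q_mz)^4=O(1)$. Next, $z^*\Delta z=\langle uu^*,B-H\rangle$, where $B=\Pi_{m,m+d}^*H\Pi_{m,m+d}$ is a copy of $B_d$ independent of $\cF_m$. By~\eqref{replica} and (ii),
\[
\E(z^*\Delta z)^4=\big\langle\E(uu^*)^{\otimes4},\E(B-H)^{\otimes4}\big\rangle=O\big((\E\,w_d^4)^{1/2}\big)=o(\delta).
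\]
Finally, let $C=z_1z_1^*$ and $\tilde C=z_2z_2^*$. The error term in~\eqref{qv} is then exactly $\langle u_1u_1^*\otimes u_2u_2^*,\mathcal E\rangle$. Its second moment is the pairing of a tensor of the form~\eqref{key} with $\mathcal E\otimes\mathcal E$. It is therefore $O(\|\mathcal E\|^2)=o(\delta^2)$. Since the matrices $zz^*$ span all Hermitian matrices, the lemma follows.
\end{proof}

For $0\le t\le t'$, consider the following statement: for all $C\ge0$ and all $n\le n'$ with $n/T\to t$ and $n'/T\to t'$,
\begin{equation}
\label{markov}
\E\big[f_C(Q_{n'})\,\big|\,\cF_n\big]-P_{t'-t}f_C(Q_n)\to0\quad\text{in }L^1.
\end{equation}

\begin{lem}
\label{short}
The relation~\eqref{markov} holds if $t'<t_0$.
\end{lem}
\begin{proof}
We use the Lindeberg--Trotter replacement. Let $J=\lfloor(n'-n)/d\rfloor$, $m_j=n+jd$ and $\varphi_j=P_{(J-j)\delta}f_C$. By Lemma~\ref{Sprop}(b), the first three derivatives of the $\varphi_j$ are uniformly bounded.

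Expand $\E[\varphi_{j+1}(Q_{m_{j+1}})\,|\,\cF_{m_j}]$ and $P_\delta\varphi_{j+1}(Q_{m_j})$ around $Q_{m_j}$ by Taylor's formula. In both expansions the first order terms vanish. By~\eqref{qv} and~\eqref{shortS}, the second order terms differ by $o(\delta)$ in $L^1$. The remainders have $L^1$ norms at most a constant times
\[
\E\|\Delta\|^3\le\big(\E\|\Delta\|^2\,\E\|\Delta\|^4\big)^{1/2}=o(\delta)\qquad\text{and}\qquad\delta^{3/2}\,\E\|Q_{m_j}\|^3=o(\delta),
\]
respectively. Since $P_\delta\varphi_{j+1}=\varphi_j$ and $J=O(1/\delta)$, summation over $j$ gives
\[
\E[f_C(Q_{m_J})\,|\,\cF_n]-P_{J\delta}f_C(Q_n)\to0\quad\text{in }L^1.
\]
It remains to note that $J\delta\to t'-t$, and that by the martingale property
\[
\E\|Q_{n'}-Q_{m_J}\|^2\le\E\|Q_{m_J+d}-Q_{m_J}\|^2=O(\delta).\qedhere
\]
\end{proof}

Taking $n=0$, we see that $Q_n\to S_t$ in law when $n/T\to t<t_0$. We record a consequence. Let $G$ be an $N\times K$ standard Gaussian matrix independent of the factors, and let $\mathsf P$ be the orthogonal projection onto the range of $W_nG$. Set
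\[
\rho_K(n)=\E\Tr\,(I-\mathsf P)W_nW_n^*.
\]
This is the expected squared distance from $W_n\xi$ to the range of $W_nG$, where $\xi$ is one more Gaussian vector. In terms of the Gram matrix $Q_n$ with $k=K+1$ and $R_j=H$, the squared distance is the ratio of determinants in Lemma~\ref{Sprop}(d), whenever $Q_n$ is invertible. It is bounded by $(Q_n)_{kk}$. If $Q_n\to S_t$ in law, the nonnegative variables $(Q_n)_{kk}$ are uniformly integrable, because they and their limit have mean one. Therefore
\begin{equation}
\label{rho}
\rho_K(n)\to e^{-Kt}\quad\text{whenever }Q_n^{(K+1)}\to S_t^{(K+1)}\text{ in law}.
\end{equation}

Beyond time $t_0$ we have no moment bounds. The next lemma avoids them by approximating $U_n$ with vectors that were started recently.

\begin{lem}
\label{restart}
Let $s=t_0/3$. The relation~\eqref{markov} holds whenever $t'-t\le s$.
\end{lem}
\begin{proof}
By Lemma~\ref{short} we may assume that $t>s$. Let $m=n-\lfloor sT\rfloor$, fix $K$, and take an $N\times K$ standard Gaussian matrix $G$ independent of everything else. For $j\ge m$ put
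\[
\tilde U_j=\Pi_{m,j}H^{1/2}G,\qquad\tilde Q_j=\tilde U_j^*H\tilde U_j,\qquad\tilde\cF_j=\cF_j\vee\sigma(G).
\]
Let $\mathsf P$ be the projection onto the range of $H^{1/2}\tilde U_n$. Choose an $\tilde\cF_n$-measurable $K\times k$ matrix $D$ with $H^{1/2}\tilde U_nD=\mathsf PH^{1/2}U_n$.

The matrix $U_m$ is independent of $(\Pi_{m,n},G)$, and $\E U_mU_m^*\le ckH$ by~\eqref{balanced}. Hence
\[
\epsilon^2:=\E\|H^{1/2}(U_n-\tilde U_nD)\|^2\le ck\,\rho_K(n-m)\to ck\,e^{-Ks},
\]
where we used~\eqref{rho}. By~\eqref{balanced}, $\epsilon$ does not change when $U_n,\tilde U_n$ are replaced by $U_{n'},\tilde U_{n'}$. Since $\E\Tr Q_j=k$, it follows that
\begin{equation}
\label{approx}
\E\|Q_j-D^*\tilde Q_jD\|\le2\sqrt k\,\epsilon+\epsilon^2,\qquad j=n,n'.
\end{equation}

For a deterministic $K\times K$ matrix $\tilde C\ge0$ set
\[
e(\tilde C)=\E\big[f_{\tilde C}(\tilde Q_{n'})\,\big|\,\tilde\cF_n\big]-P_{t'-t}f_{\tilde C}(\tilde Q_n).
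\]
Lemma~\ref{short}, applied to the product started at $m$, shows that $e(\tilde C)\to0$ in $L^1$. The function $e$ is bounded by one and is Lipschitz with constant $2\Tr\tilde Q_n$. So it tends to zero in probability uniformly on compact sets. The matrices $D$ are tight, because $D^*\tilde Q_nD\le Q_n$ and $\tilde Q_n$ converges in law to an invertible matrix. Consequently $e(DCD^*)\to0$ in $L^1$. By Lemma~\ref{Sprop}(c), this means that
\[
\E\big[f_C(D^*\tilde Q_{n'}D)\,\big|\,\tilde\cF_n\big]-P_{t'-t}f_C(D^*\tilde Q_nD)\to0\quad\text{in }L^1.
\]
The functions $f_C$ and $P_{t'-t}f_C$ are Lipschitz, and conditioning on $G$ does not affect $Q_{n'}$. Thus, by~\eqref{approx}, the upper limit of the $L^1$ norm in~\eqref{markov} is $O(e^{-Ks/2})$. Let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gram}]
Insert intermediate times so that consecutive ones differ by at most $t_0/3$. Starting from $Q_0\to I$ and applying~\eqref{markov} inductively, we obtain convergence of the joint Laplace transforms $\E\prod_jf_{C_j}(Q_{n_j})$ to those of $S$.
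\end{proof}

\section{Asymptotic analysis of the moments}
\label{S7}
In this section $\E X^*X=I$, and the law of $X$ is invariant under conjugation by monomial matrices with nonzero entries in $\mu$. The matrix $\E XX^*$ commutes with all of them, so it equals $I$ as well. Thus $H=N^{-1/2}I$.

Fix $q\le4$ and $N\ge8$, and take vectors $y^1,\ldots,y^{2q}\in\F^N$. Let $\hat y^j=\bar y^j$ for odd $j$, and $\hat y^j=y^j$ for even $j$. Call a set $b\subset\{1,\ldots,2q\}$ \textit{admissible} if its numbers of odd and even elements are congruent modulo $|\mu|$. Such a set has even size. From now on, partitions have admissible blocks, and $|\pi|$ is the number of blocks of $\pi$. The forms
\[
f_\pi=\prod_{b\in\pi}f_b,\qquad f_b(y)=\sum_{i=1}^N\prod_{j\in b}\hat y^j_i,
\]
are a basis of the multilinear forms in $\hat y^1,\ldots,\hat y^{2q}$ that are invariant under the monomial group. Hence there is a matrix $\sR$, of size independent of $N$, such that
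\[
\E f_\pi(\Pi_ny)=\sum_{\pi'}(\sR^n)_{\pi\pi'}f_{\pi'}(y).
\]

A partition is a \textit{pairing} if all its blocks have size two. In that case $f_\pi(y)$ is a product of entries of the Gram matrix $Q$ of the vectors, and we also denote it by $f_\pi(Q)$. Define a matrix $\sL$ indexed by pairings as follows. Its diagonal entries are $\tau\binom q2$. The entry $\sL_{\pi\pi'}$ is $1$ if $\pi'$ differs from $\pi$ in exactly two blocks, and all other entries vanish. It\^o's formula and~\eqref{bracket} give
\begin{equation}
\label{Smoments}
P_tf_\pi=\sum_{\pi'}(e^{t\sL})_{\pi\pi'}f_{\pi'}.
\end{equation}

\begin{lem}
\label{transfer}
Suppose that for $q\le4$, whenever $n/T\to t$, the rows of $\sR^n$ indexed by pairings are bounded, both for $X$ and for $X^*$. Suppose also that the submatrix of $\sR^n$ indexed by pairings tends to $e^{t\sL}$. Then $X$ satisfies the assumptions of the first part of Theorem~\ref{general}. Moreover, $\E Z_n^2\to\E(S_t)_{11}(S_t)_{22}$.
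\end{lem}
\begin{proof}
Write
\[
\E\prod_{j=1}^q(y^{2j-1})^*(\Pi_n^*\Pi_n-I)y^{2j}=\sum_\pi c_\pi f_\pi(y).
\]
Expanding the product, we see that the $c_\pi$ are bounded. For pairings they converge to the numbers $c_\pi(t)$ defined by
\[
\E\prod_{j=1}^q\big(Q^{1/2}S_tQ^{1/2}-Q\big)_{2j-1,2j}=\sum_\pi c_\pi(t)f_\pi(Q).
\]
For $q=4$,~\eqref{shortS} gives $c_\pi(t)=O(t^2)$. For $q=2$, let $\iota=\{\{1,2\},\{3,4\}\}$. Then~\eqref{Smoments} gives $c_\iota(t)=\tau t+O(t^2)$, and $c_\pi(t)=t+O(t^2)$ for each of the $2/\beta$ other pairings.

The coefficient tensors of $f_\pi$ and $f_{\pi'}$ have inner product $N^{|\pi\vee\pi'|}$. This equals $N^q$ if $\pi=\pi'$ is a pairing, and is at most $N^{q-1}$ otherwise. Therefore, by~\eqref{replica},
\[
\E\,w_n^q\to\sum_{\pi\text{ pairing}}c_\pi(t)^2.
\]
In the same way, $\Var Z_n\to c_\iota(t)$ and $\E\,p_n\to c_{\{\{1,4\},\{2,3\}\}}(t)$. This proves~\eqref{smallt} and the last claim. The same computation for $X^*$, without centering, shows that $\E\langle A_n,A_n'\rangle^4$ is bounded. Now apply Remark~\ref{diagonal}.
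\end{proof}

\begin{lem}
\label{invariant}
The assumptions of Lemma~\ref{transfer} hold with $T=N$ and $\tau=0$ for real and complex Ginibre matrices divided by $\sqrt N$, and for~\eqref{clifford} with Haar distributed $V,V'$.
\end{lem}
\begin{proof}
These matrices are unitarily invariant on both sides and have the same law as their adjoints. By invariance, the rows of $\sR$ indexed by pairings are supported on pairings. Moreover, the Gram matrix of the vectors $Xy^j$ has the law of $Q^{1/2}MQ^{1/2}$, where $M$ is the $2q\times2q$ corner of $X^*X$. We have $\E M=I$, $\E\|M-I\|^4=O(N^{-2})$, and
\[
\E\Tr C(M-I)\,\Tr\tilde C(M-I)=\frac2{\beta N}\Tr C\tilde C+O(N^{-2}).
\]
In the Ginibre case these are the moments of a Wishart matrix. In the case~\eqref{clifford}, $z^*Mz/2$ has the distribution $\mathrm{Beta}(N/2,N/2)$ for a unit vector $z$, and the covariance equals $(N\Tr C\tilde C-\Tr C\Tr\tilde C)/(N^2-1)$. Expanding $f_\pi(Q^{1/2}MQ^{1/2})$ around $M=I$, we get $\sR=I+\sL/N+o(1/N)$ on pairings.
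\end{proof}

\begin{lem}
\label{sparselemma}
The assumptions of Lemma~\ref{transfer} hold for the matrix $X$ of Theorem~\ref{sparse}, with $T=N^2/\nu$ and the stated $\tau$.
\end{lem}
\begin{proof}
We have $\E Y^*Y=(1+\kappa_1/N)I$. The function $\kappa_p-p\kappa_1$ is convex in $p$, vanishes at $p=1$, and is negative at $p=4$. Hence
\begin{equation}
\label{gap}
\kappa_p<p\kappa_1,\qquad1<p\le4.
\end{equation}

\textit{Step 1: the structure of $\sR$.} Put $\Delta_b=f_b(Yy)-f_b(y)$. Then
\begin{equation}
\label{expand}
\E f_\pi(Xy)=(1+\kappa_1/N)^{-q}\sum_{J\subset\pi}f_{\pi\setminus J}(y)\;\E\prod_{b\in J}\Delta_b.
\end{equation}
Each $\Delta_b$ involves only the $r$ chosen coordinates. Averaging over $D$ leaves only admissible patterns of coinciding indices. So, for nonempty $J$,
\begin{equation}
\label{patterns}
\E\prod_{b\in J}\Delta_b=\sum_\varpi\frac{\gamma_{J,\varpi}\,f^\circ_\varpi(y)}{N(N-1)\cdots(N-|\varpi|+1)}.
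\end{equation}
Here $\varpi$ runs over the partitions of the union of the blocks in $J$, and $\gamma_{J,\varpi}$ does not depend on $N$. The form $f_\varpi^\circ$ is the multiple sum defining $f_\varpi$, restricted to distinct indices. It equals $f_\varpi$ plus a fixed linear combination of the $f_{\varpi'}$ with $\varpi'$ strictly coarser than $\varpi$.

For $J=\varpi=\{b\}$, the coefficient is
\[
\kappa_b=\E\sum_{s,u}\bar g_{su}^{\,j}\,g_{su}^{\,|b|-j}-r,
\]
where $j$ is the number of odd elements of $b$. Thus $\operatorname{Re}\kappa_b\le\kappa_{|b|/2}$, and $\kappa_b=\kappa_1$ for a pair. By~\eqref{gap}, the number
\[
\lambda_\pi=\sum_{b\in\pi}\kappa_b-q\kappa_1
\]
is zero for pairings and has negative real part otherwise. We split matrices into blocks, with the index $0$ for pairings and $1$ for the other partitions.

\textit{Step 2: boundedness.} By~\eqref{expand} and~\eqref{patterns}, $\sR=I+\Lambda/N+O(N^{-2})$, and only the terms with $|\varpi|=1$ contribute off the diagonal of $\Lambda$. These terms merge blocks. Hence $\Lambda$ is triangular with diagonal $\lambda_\pi$, and its columns indexed by pairings vanish. It is therefore similar to $\diag(0,\Lambda_{11})$, where the spectrum of $\Lambda_{11}$ lies in the open left half-plane. In a suitable norm independent of $N$, the matrix $I+\Lambda/N$ is a contraction for large $N$. So $\sR^n$ is bounded for $n=O(N^2)$. The same argument applies to $X^*$, which is built from $g^*$ and has the same $\kappa_p$.

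\textit{Step 3: the limit on pairings.} Pass to the basis $F_\pi=N^{-|\pi|}f_\pi$. This does not change the submatrix of $\sR^n$ indexed by pairings. In the new basis, the term of~\eqref{expand} labelled by $J$, $\varpi$ and a coarsening $\varpi'$ of $\varpi$ has order $N^{-|J|-|\varpi|+|\varpi'|}$. The matrix becomes
\[
\hat\sR=I+\hat\Lambda/N+\hat E/N^2+O(N^{-3}).
\]
The off-diagonal entries of $\hat\Lambda$ come from splitting one block. So $\hat\Lambda$ is triangular with diagonal $\lambda_\pi$, and its rows indexed by pairings vanish.

Put $\mathsf V=-\hat\Lambda_{11}^{-1}\hat\Lambda_{10}$. For a bounded initial vector, let $v(n)=\hat\sR^nv(0)$ and $e=v_1-\mathsf Vv_0$. Then
\begin{align*}
e(n+1)&=(I+\hat\Lambda_{11}/N)e(n)+O(N^{-2}|v(n)|),\\
v_0(n+1)&=v_0(n)+N^{-2}(\hat E_{00}+\hat E_{01}\mathsf V)v_0(n)+O(N^{-2}|e(n)|+N^{-3}|v(n)|).
\end{align*}
In a suitable norm, $I+\hat\Lambda_{11}/N$ contracts by a factor $1-c/N$. Hence, for $n=O(N^2)$, the vector $v(n)$ is bounded and $e(n)=O(e^{-cn/N}+1/N)$. It follows that
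\[
(\hat\sR^n)_{00}\to\exp\big(s(\hat E_{00}+\hat E_{01}\mathsf V)\big),\qquad n/N^2\to s.
\]
It remains to show that $\hat E_{00}+\hat E_{01}\mathsf V=\nu\sL$.

\textit{Step 4: the coefficients.} For a pair $b$ we have exactly $\E\Delta_b=\kappa_1f_b/N$. For two disjoint pairs $b$ and $b'$,
\[
N^{-2}\,\E\Delta_b\Delta_{b'}=N^{-2}\Big(\nu_0F_{b\cup b'}+\nu_1F_bF_{b'}+\nu_2\sum_\varpi F_\varpi\Big)+O(N^{-3}).
\]
Here $F_b=f_b/N$, the sum runs over the pairings of $b\cup b'$ other than $\{b,b'\}$, and
\[
\nu_0=\E\sum_sh_{ss}^2,\qquad\nu_1=\E\sum_{s\ne u}h_{ss}h_{uu},\qquad\nu_2=\E\sum_{s\ne u}|h_{su}|^2.
\]
The terms of~\eqref{expand} with $|J|\le1$, together with the normalization, add $-\binom q2\kappa_1^2$ to the diagonal of $\hat E_{00}$.

Now let $\pi'$ consist of the block $b\cup b'$ and of pairs. The row $\pi'$ of $\hat\Lambda$ has $\kappa_2-2\kappa_1$ on the diagonal. Its other nonzero entries are equal to
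\[
\eta=\E\sum_s\sum_{u\ne u'}|g_{su}|^2|g_{su'}|^2,
\]
and they are located at the pairings obtained by splitting $b\cup b'$. Since $\hat\Lambda_{10}+\hat\Lambda_{11}\mathsf V=0$, the row $\pi'$ of $\mathsf V$ equals $\theta=\eta/(2\kappa_1-\kappa_2)$ at these pairings and zero elsewhere.

Consequently, $\hat E_{00}+\hat E_{01}\mathsf V$ has the pattern of $\sL$. Its diagonal entries are $\binom q2(\nu_1+\theta\nu_0-\kappa_1^2)$, and its nonzero off-diagonal entries are $\nu_2+\theta\nu_0$. We have
\[
\eta+\kappa_2-2\kappa_1=\E\sum_s\tilde h_{ss}^2,
\]
so that $(\theta-1)\nu_0=\chi$. Also $\nu_0+\nu_2=\E\Tr h^2$, $\nu_0+\nu_1=\E(\Tr h)^2$ and $\kappa_1=\E\Tr h$. The two entries are therefore $\binom q2\nu\tau$ and $\nu$, as required.
\end{proof}

\section{Singular values in terms of the Gram matrices}
\label{S8}
\begin{proof}[Proof of Proposition~\ref{limit} and of the first part of Theorem~\ref{general}]
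Let $X$ satisfy the assumptions of Theorem~\ref{general}, and take $R_j=H$ in Section~\ref{S6}. Then $Q_n=G^*W_n^*W_nG$ with an $N\times k$ standard Gaussian matrix $G$. The nonzero eigenvalues of $Q_n/k$ are those of $W_nGG^*W_n^*/k$. For any deterministic matrix $W$, Wick's formula gives
\begin{equation}
\label{wick}
\E\big\|W(GG^*/k-I)W^*\big\|^2\le\frac2k\,(\Tr W^*W)^2.
\end{equation}
Let $\lambda^{(k)}(n)$ be the decreasing sequence of eigenvalues of $Q_n/k$. By~\eqref{wick}, the Hoffman--Wielandt inequality and $\E Z_n=1$,
\begin{equation}
\label{HW}
\E\,\|\lambda^{(k)}(n)-x(n)\|_{\ell^2}\le\sqrt{2/k}\qquad\text{for all }N\text{ and }n.
\end{equation}

For fixed $k$, Proposition~\ref{gram} shows that the joint law of the $\lambda^{(k)}(n_j)$ converges to that of the spectra of the $S^{(k)}_{t_j}/k$. By~\eqref{HW}, the latter laws form a Cauchy sequence in $k$ for the Prokhorov metric on $(\ell^2)^r$, and the joint law of the $x(n_j)$ converges to their limit. Ginibre matrices satisfy the assumptions with $\tau=0$, by Lemmas~\ref{transfer} and~\ref{invariant}. This proves that $\fx^\beta$ exists. For general $X$ and $\tau$, the limit is $\fx^{\beta,\tau}$ by Lemma~\ref{Sprop}(a).

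A projection of rank at most $K$ captures at most the $K$ largest eigenvalues. So~\eqref{rho}, which now holds for all $t$, gives
\[
\E\sum_{i>K}x_i(n)\le\rho_K(n)\to e^{-Kt}.
\]
By Fatou's lemma the limit satisfies the same tail bound. Hence it is summable, and the convergence holds in $\ell^1$.

The matrix $Q_n$ has the law of $\sum_ix_i(n)\xi_i\xi_i^*$, where the $\xi_i$ are independent standard Gaussian vectors in $\F^k$. Passing to the limit, we obtain
\begin{equation}
\label{mixture}
S_t^{(k)}\overset{\mathrm{law}}{=}\sum_i\fx_i^{\beta,\tau}(t)\,\xi_i\xi_i^*.
\end{equation}
The left-hand side is invertible for every $k$, so all the $\fx_i^{\beta,\tau}(t)$ are positive.

Finally, take complex Ginibre factors and $M/N\to\alpha$. The points $\log x_i(M)+\alpha/2$ differ from those of Theorem~\ref{LWWthm} by the shift $\alpha/2-(M+1)/(2N)\to0$. Locally uniform convergence of the kernels implies that they converge in law, in the vague topology, to the critical process. By the convergence in $\ell^1$, they also converge to the points $\log\fx_i^2(\alpha)+\alpha/2$. The two limits therefore coincide.
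\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{general}]
We first show that
\[
M=H^{1/2}\Pi_n(R-H)\Pi_n^*H^{1/2}
\]
satisfies $\|M\|\to0$ in probability. Take $U_0$ with $k$ columns of covariance $R$ followed by $k$ columns of covariance $H$. Put $J=\diag(I_k,-I_k)$ and $M_k=k^{-1}H^{1/2}U_nJU_n^*H^{1/2}$. By~\eqref{wick},
\[
\E\|M-M_k\|\le2\sqrt{2/k}.
\]
Also $\|M_k\|^2=k^{-2}\Tr(JQ_n)^2$. By Proposition~\ref{gram}, $\|M_k\|$ has a limit law that does not depend on $R$. For $R=H$ we have $M=0$, so this limit law has mean at most $2\sqrt{2/k}$. Letting $k\to\infty$ proves the claim.

Since $L\le cH$, we get $\|L^{1/2}\Pi_n(R-H)\Pi_n^*L^{1/2}\|\le c\|M\|\to0$. By the Hoffman--Wielandt inequality, we may replace $R$ by $H$. The matrix $\Pi_n^*$ is a product of $n$ independent copies of $X^*$, so the same argument allows us to replace $L$ by $H$.
\end{proof}

\section{Proof of Theorem~\ref{main} and of its consequences}
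\label{S9}
\begin{proof}[Proof of Theorem~\ref{main}]
Assume~\eqref{Ca}--\eqref{Cc}. We verify~\eqref{smallt} and (iii).

Since $X$ and $X^*$ have the same law, so do $A_n$ and $B_n$. Let $B=\Pi_{n,2n}^*H\Pi_{n,2n}$, which is a copy of $B_n$ independent of $A_n$. Then $Z_{2n}=\langle A_n,B\rangle$. In particular $\E\langle A_n,A_n'\rangle^4=\E Z_{2n}^4$, and (iii) follows from~\eqref{Cc}.

Write
\[
Z_{2n}-1=\zeta+\zeta'+w,
\]
where
\[
\zeta=\langle A_n-H,H\rangle,\qquad\zeta'=\langle H,B-H\rangle,\qquad w=\langle A_n-H,B-H\rangle.
\]
The variables $\zeta$ and $\zeta'$ are independent copies of $Z_n-1$. The variable $w$ has the law of $w_n$, and $\E[w\,|\,A_n]=\E[w\,|\,B]=0$. So the three terms are orthogonal, and~\eqref{Cb} gives
\[
\E\,w^2=\Var Z_{2n}-2\Var Z_n\doteq(\tau^2+2/\beta)t^2+o(t^2).
\]

Let $v=\zeta+\zeta'$. By~\eqref{Cb} and~\eqref{Cc},
\[
\E\,v^4=2\,\E\zeta^4+6(\E\zeta^2)^2\doteq12\tau^2t^2+o(t^2),\qquad\E(v+w)^4\doteq12\tau^2t^2+o(t^2).
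\]
We use the identity
\[
(v+w)^4=v^4+4v^3w+\tfrac13w^4+\tfrac23w^2(3v+w)^2,
\]
which yields
\[
\tfrac13\E\,w^4\le\E(v+w)^4-\E\,v^4-4\,\E\,v^3w.
\]
In the expansion of $\E v^3w$, the terms $\E\zeta^3w$ and $\E\zeta'^3w$ vanish. The remaining terms are bounded by a constant times
\[
\big(\E\zeta^4\;\E\zeta'^2\;\E w^2\big)^{1/2}\doteq o(t^2),
\]
because the three factors are of order at most $t^2$, $t$ and $t^2$. Hence $\E w^4\doteq o(t^2)$. This proves~\eqref{smallt}, and Theorem~\ref{general} applies by Remark~\ref{diagonal}.

For the converse, note that $p_n\le Z_n^2$. By uniform integrability, the left-hand sides of~\eqref{Ca}--\eqref{Cc} converge to the corresponding moments of $\fx^{\beta,\tau}(t)$. By~\eqref{mixture}, these are
\[
\E|(S_t)_{12}|^2,\qquad\E(S_t)_{11}(S_t)_{22}-1,\qquad\E\prod_{j=1}^4\big((S_t)_{jj}-1\big).
\]
By~\eqref{shortS} and Wick's formula, the first one is $t+o(t)$ and the third one is $3\tau^2t^2+o(t^2)$. By~\eqref{bracket},
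\[
\frac d{dt}\,\E(S_t)_{11}(S_t)_{22}=\tau\,\E(S_t)_{11}(S_t)_{22}+\frac2\beta\,\E|(S_t)_{12}|^2,
\]
which gives the expansion~\eqref{Cb} for the second one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
The normalization~\eqref{balanced} and the assumptions of Theorem~\ref{general} depend only on the tensors $\E(X\otimes\bar X)^{\otimes q}$ with $q\le4$. So (a) follows from Lemmas~\ref{transfer} and~\ref{invariant}.

The Clifford group is a unitary $3$-design~\cite{Webb,Zhu}. This means that $\E(V\otimes\bar V)^{\otimes q}$ is the same as for the Haar measure when $q\le3$. Hence all the moments named in (b) agree with those of the Haar model. For that model,~\eqref{Ca} and~\eqref{Cb} follow from Lemma~\ref{transfer} and the expansion of $\E(S_t)_{11}(S_t)_{22}$ above.

On the other hand, consider the nonnegative multiples of projections onto stabilizer codes. This class contains $I$ and is preserved by Clifford conjugation. By the measurement rule of the stabilizer formalism~\cite{Gottesman}, it is also preserved by $E\mapsto(I+\sigma)E(I+\sigma)$. So it contains $\Pi_n\Pi_n^*$, and therefore $x_2(n)\in\{0,x_1(n)\}$. This property is closed in $\ell^1$. It fails almost surely for $\fx^{2,\tau}(t)$, because all its terms are positive and the critical process is simple.
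\end{proof}

\begin{proof}[Proof of Theorem~\ref{sparse} and of Corollary~\ref{SL}]
The theorem follows from~\eqref{gap}, Lemmas~\ref{transfer} and~\ref{sparselemma}, and Theorem~\ref{general}. For the corollary, take
\[
g=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad h=\begin{pmatrix}0&1\\1&1\end{pmatrix},\qquad\tilde h=\begin{pmatrix}1&1\\1&0\end{pmatrix}.
\]
Then $Y$ is a step of the walk, and $\kappa_p=1$ for all $p$. We find $\chi=1$, $\nu=4$ and $\tau=1/4$. Thus
\[
\log s_j^2-\log N-n\log(1+1/N)\longrightarrow\log\fx_j^\beta(\alpha)+\frac{\sqrt\alpha}2\,\mathcal G-\frac\alpha8.
\]
Since $n\log(1+1/N)=n/N-\alpha/8+o(1)$, this is the first claim. The second one follows from Proposition~\ref{limit}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ahn} A.~Ahn, \textit{Extremal singular values of random matrix products and Brownian motion on $\mathrm{GL}(N,\C)$}, Probab. Theory Related Fields \textbf{187} (2023); arXiv:2201.11809.
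\bibitem{ABK} G.~Akemann, Z.~Burda, and M.~Kieburg, \textit{From integrable to chaotic systems: universal local statistics of Lyapunov exponents}, Europhys. Lett. \textbf{126} (2019); arXiv:1809.05905.
\bibitem{AM} T.~Assiotis and Z.~S.~Mirsajjadi, \textit{ISDE with logarithmic interaction and characteristic polynomials}, preprint, 2024.
\bibitem{Berezin} S.~Berezin, \textit{Critical process: rigidity and variance saturation}, arXiv:2612.01759.
\bibitem{BS} S.~Berezin and E.~Strahov, \textit{Gap probability for products of random matrices in the critical regime}, arXiv:2107.06169.
\bibitem{CGW} F.~R.~K.~Chung, R.~L.~Graham, and R.~M.~Wilson, \textit{Quasi-random graphs}, Combinatorica \textbf{9} (1989).
\bibitem{CD} J.~Cook and B.~Derrida, \textit{Lyapunov exponents of large, sparse random matrices and the problem of directed polymers with complex random weights}, J. Stat. Phys. \textbf{61} (1990).
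\bibitem{DLNZ} A.~De Luca, C.~Liu, A.~Nahum, and T.~Zhou, \textit{Universality classes for purification in nonunitary quantum processes}, arXiv:2312.17744.
\bibitem{EHK} D.~E.~Evans and R.~H{\o}egh-Krohn, \textit{Spectral properties of positive maps on $C^*$-algebras}, J. London Math. Soc. (2) \textbf{17} (1978).
\bibitem{Gerbino} F.~Gerbino, D.~Kim, G.~Giachetti, A.~De Luca, and X.~Turkeshi, \textit{Universal purification dynamics in real non-unitary quantum processes}, arXiv:2603.10751.
\bibitem{Gottesman} D.~Gottesman, \textit{Stabilizer codes and quantum error correction}, Ph.D. thesis, Caltech, 1997.
\bibitem{HJ} B.~Hanin and T.~Jiang, \textit{Global universality of singular values in products of many large random matrices}, arXiv:2503.07872.
\bibitem{HN} B.~Hanin and M.~Nica, \textit{Products of many large random matrices and gradients in deep neural networks}, Comm. Math. Phys. \textbf{376} (2020).
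\bibitem{Katz} N.~M.~Katz, \textit{Larsen's alternative, moments, and the monodromy of Lefschetz pencils}, in Contributions to Automorphic Forms, Geometry, and Number Theory, Johns Hopkins Univ. Press, 2004.
\bibitem{LDNR} M.~Li, J.~de Dios Pont, M.~Nica, and D.~M.~Roy, \textit{Geometric Dyson Brownian motions and the free log-normal limit for a non-square Gaussian matrix product}, arXiv:2606.30831.
\bibitem{LNR} M.~Li, M.~Nica, and D.~M.~Roy, \textit{The neural covariance SDE: shaped infinite depth-and-width networks at initialization}, Adv. Neural Inf. Process. Syst. \textbf{35} (2022).
\bibitem{LWW} D.-Z.~Liu, D.~Wang, and Y.~Wang, \textit{Lyapunov exponent, universality and phase transition for products of random matrices}, Comm. Math. Phys. \textbf{399} (2023); arXiv:1810.00433.
\bibitem{LiuZou} D.-Z.~Liu and G.~Zou, \textit{GOE edge universality for products of real Ginibre matrices}, arXiv:2612.38259.
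\bibitem{Magni} B.~Magni, F.~Gerbino, X.~Turkeshi, and A.~De Luca, \textit{Universal purification dynamics of monitored Clifford circuits}, arXiv:2607.06683.
\bibitem{NRW} J.~R.~Norris, L.~C.~G.~Rogers, and D.~Williams, \textit{Brownian motions of ellipsoids}, Trans. Amer. Math. Soc. \textbf{294} (1986).
\bibitem{NP} D.~Nualart and G.~Peccati, \textit{Central limit theorems for sequences of multiple stochastic integrals}, Ann. Probab. \textbf{33} (2005).
\bibitem{OV} G.~Olshanski and A.~Vershik, \textit{Ergodic unitarily invariant measures on the space of infinite Hermitian matrices}, Amer. Math. Soc. Transl. Ser. 2 \textbf{175} (1996).
\bibitem{TV} T.~Tao and V.~Vu, \textit{Random matrices: universality of local eigenvalue statistics}, Acta Math. \textbf{206} (2011).
\bibitem{Webb} Z.~Webb, \textit{The Clifford group forms a unitary 3-design}, Quantum Inf. Comput. \textbf{16} (2016).
\bibitem{Zhu} H.~Zhu, \textit{Multiqubit Clifford groups are unitary 3-designs}, Phys. Rev. A \textbf{96} (2017).
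\end{thebibliography}

\end{document}
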